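\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\vp}{\varphi}
\newcommand{\tvp}{\tilde{\varphi}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\vy}{\mathbf{y}}

\title[The Bolker condition and injectivity]{The Bolker condition does not imply injectivity for Radon transforms over hypersurfaces in $\mathbb{R}^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

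\begin{document}

\begin{abstract}
We study the Radon transform which integrates a compactly supported function, in surface area measure and without a weight, over an $n$-parameter family of smooth hypersurfaces in $\rr^n$, $n\geq 3$. We prove that the Bolker condition does not imply injectivity, even when all singularities are visible. Every family which satisfies the Bolker condition is a limit in $C^r$, for each $r<(n+1)/2$, of smooth families which also satisfy it and whose transforms annihilate a nonzero smooth function. Thus Mukhometov's theorem for plane curves has no analogue for hypersurfaces. Conversely, we prove that stable injectivity survives all perturbations which are small in $C^r$ for some $r>(n+1)/2$. This finds the critical regularity in a question of Homan and Zhou. We apply the results to hyperplanes, to spheres, and to surfaces of revolution with centers on a cylinder.
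\end{abstract}

\maketitle

\noindent\textbf{Keywords} - generalized Radon transforms, Bolker condition, injectivity, surfaces of revolution, microlocal analysis

\section{Introduction}

This paper concerns the generalized Radon transform, $R$, which takes a compactly supported function on $\rr^n$ to its integrals over an $n$-parameter family of smooth hypersurfaces. We ask what the geometry of the family can say about the injectivity of $R$.

Such transforms model ultrasound reflection tomography, Compton scatter tomography and seismic imaging. Their analysis usually has two stages. One first verifies the Bolker condition, which makes the normal operator pseudodifferential \cite{GS,Q80}. This excludes artifacts, and if all singularities are visible it makes the kernel finite dimensional. One then proves injectivity by a separate argument, based on a symmetry or on real-analyticity \cite{BQ,MST}. See \cite{JR} for a recent survey. It is natural to ask whether the second stage is needed.

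In \cite{WHQ}, Webber, Holman and Quinto carry out both stages for surfaces of revolution with centers on a generalized cylinder. They characterize the Bolker condition for arbitrary smooth profile curves. Their injectivity theorems use translation invariance along the cylinder, and assume that the cylinder is real-analytic.

In \cite{Mu}, Mukhometov proves that the second stage is not needed in the plane. The unweighted transform over any smooth regular family of curves is injective. In \cite{Bo}, Boman shows that this is false if a smooth positive weight is allowed, and Goncharov and Novikov \cite{GN} give non-injective weighted transforms over hyperplanes in higher dimensions. In these examples the surfaces are flat and the kernel is created by the weight. They leave open the unweighted problem for $n\geq 3$.

In \cite{HZ}, Homan and Zhou consider the families introduced by Beylkin \cite{Be}. They prove that injectivity and stability hold for analytic families and persist under perturbations which are small in $C^K$, for some $K\gg n$. They ask for the least regularity in their perturbation estimate, and suggest that $C^n$ should be enough.

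In \cite{ALLS}, Alvarez, Lefeuvre, Lowe and Smith study the transform over minimal discs, and other discs of prescribed curvature, in a Riemannian $3$-ball. They prove the Bolker condition and generic injectivity, and conjecture that injectivity always holds for their class of smooth metrics.

Here we settle the unweighted problem and find the critical regularity, in every dimension $n\geq3$.
\begin{enumerate}
\item Any family which satisfies the Bolker condition can be deformed inside a ball so that it remains smooth, still satisfies the Bolker condition, and has a non-injective transform. The deformation is arbitrarily small in $C^r$ for $r<(n+1)/2$. The null function can be prescribed on any compact subset of the ball (Theorem \ref{thm:flex}).
\item Stable injectivity is an open condition in $C^r$ for $r>(n+1)/2$ (Theorem \ref{thm:rigid} and Corollary \ref{cor:critical}). So the exponent $(n+1)/2$ cannot be improved in either direction.
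\item For surfaces of revolution as in \cite{WHQ}, with centers on a finite piece of the cylinder, injectivity is destroyed by $C^\infty$-small changes of the profile, once the profile may depend on the center (Theorem \ref{thm:rev}).
\end{enumerate}

The exponent has a simple origin. A curved wave of frequency $\Lambda$ has integrals of size $\Lambda^{-(n-1)/2}$. A corrugation of the surface, with the same frequency and height $\ve$, changes such an integral by about $\ve\Lambda$. So corrugations of height $\Lambda^{-(n+1)/2}$ can cancel all the data. For $n\geq4$ they are small in $C^2$, and the Bolker condition is preserved automatically. The physical case $n=3$ is borderline. There we spread the corrugation over many scales around the point where the surface touches a wave front, and gain a logarithm.

Two ingredients are borrowed. Near the edge of its support, our null function is a sum of thin layers which oscillate along the edge, as in Boman's example \cite{Bo}. In the proof of openness, we smooth the phase at the square root of the frequency, as Smith does for wave equations with rough coefficients \cite{Sm}.

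Section \ref{sect:defns} fixes the definitions. Section \ref{sect:flex} contains the construction of non-injective transforms, and section \ref{sect:rigid} the perturbation theorem. Section \ref{sect:examples} treats hyperplanes, spheres, and surfaces of revolution.

\section{Definitions}\label{sect:defns}

Let $X\subset\rr^n$ be open, and let $\Theta$ be a compact smooth manifold of dimension $n-1$, possibly with boundary. We write $y=(\theta,p)$ for points of $Y=\Theta\times\rr$. The symbol $\nabla$ denotes the gradient in $x$. Norms involving $\theta$ are taken in a fixed finite atlas, and $C^r$ is the H\"older space when $r$ is not an integer. We write $A\asymp B$ if $A/B$ lies between two positive constants.

\begin{definition}
A \emph{defining function} is a real function $\vp\in C^\infty(X\times\Theta)$ with $\nabla\vp\neq0$. Its surfaces, their unit normals, and its Radon transform are
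\[
\Sigma_y=\{x\in X:\vp(x,\theta)=p\},\qquad \nu=\frac{\nabla\vp}{|\nabla\vp|},\qquad
R_\vp f(y)=\int_{\Sigma_y}f\dd A,
\]
where $\dd A$ is Euclidean surface area.
\end{definition}

The operator $R_\vp$ is a Fourier integral operator with phase $\sigma(p-\vp(x,\theta))$. The left projection of its canonical relation is $(x,\theta,\sigma)\mapsto(\theta,\vp;-\sigma\,\mathrm{d}_\theta\vp,\sigma)$. Thus the usual Bolker condition takes the following form.

\begin{definition}
We say that $\vp$ satisfies the \emph{Bolker condition} if, for each $\theta\in\Theta$, the map
\[
G_\theta:X\to\rr\times T^*_\theta\Theta,\qquad G_\theta(x)=(\vp(x,\theta),\mathrm{d}_\theta\vp(x,\theta)),
\]
is an injective immersion. A nonzero covector at $x$ is \emph{visible} if it is parallel to $\nabla\vp(x,\theta)$ for some $\theta$.
\end{definition}

Let $\Psi(x,y)$ be a smooth nonvanishing multiple of $\vp-p$. Then the maps $G_\theta$ are immersions if and only if
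\begin{equation}\label{rot}
\text{the bilinear form $\Psi_{xy}$ is nondegenerate on $\ker\Psi_x\times\ker\Psi_y$ wherever $\Psi=0$.}
\end{equation}
Indeed, this is immediate for $\Psi=\vp-p$, and a nonvanishing factor only rescales the restricted form.

If $\vp$ is real-analytic and satisfies the Bolker condition, then $R_\vp$ is injective on compactly supported functions. This follows from analytic microlocal regularity and the microlocal Holmgren theorem \cite{BQ,HZ,MST}. We use this fact only to describe examples.

\begin{lemma}\label{lem:global}
Let $\vp$ satisfy the Bolker condition, and let $B$ be a ball with $\overline B\subset X$. Suppose that $\tvp=\vp$ for $x\notin B$, that $\|\tvp-\vp\|_{C^1}$ is sufficiently small, and that the maps $\tilde G_\theta$ of $\tvp$ are immersions. Then $\tvp$ satisfies the Bolker condition.
\end{lemma}

\begin{proof}
By compactness, $\tilde G_\theta(\overline B)$ lies in the open set $G_\theta(X)$ for all $\theta$. So $G_\theta^{-1}\circ\tilde G_\theta$ is a local diffeomorphism of $X$ which is the identity outside $B$. It extends to a proper local diffeomorphism of $\rr^n$. This is a covering map, and hence injective.
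\end{proof}

\begin{definition}
An open ball $B$ of radius $b$ is \emph{admissible} for $\vp$ if $\overline B\subset X$ and $b\,\|\nabla^2\vp\|\leq|\nabla\vp|/100$ on $\overline B\times\Theta$.
\end{definition}

Every sufficiently small ball about a point of $X$ is admissible. For hyperplanes, every ball is admissible.

We use stationary and non-stationary phase \cite[section 7.7]{Ho}, the Cotlar--Stein lemma \cite[chapter VII]{St}, and the following theorem.

\begin{theorem}[Calder\'on--Vaillancourt \cite{CV}]\label{thm:CV}
Suppose that
\[
|\partial_{x,x'}^\alpha\partial_\eta^\beta b(x,x',\eta)|\leq C_{\alpha\beta}(1+|\eta|)^{(|\alpha|-|\beta|)/2}
\]
for all $\alpha,\beta$. Then the operator with kernel $\int e^{i(x-x')\cdot\eta}b\dd\eta$ is bounded on $L^2(\rr^n)$. Its norm is at most a dimensional constant times the largest of finitely many $C_{\alpha\beta}$.
\end{theorem}

\section{Non-injective transforms which satisfy the Bolker condition}\label{sect:flex}

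Our first main theorem is the following.

\begin{theorem}\label{thm:flex}
Let $n\geq3$, let $\vp$ satisfy the Bolker condition, and let $B$ be an admissible ball. Let $K\subset B$ be compact, and let $f_0$ be a smooth function supported in $K$. Let $0\leq r<(n+1)/2$ and $\ve>0$. Then there are a smooth defining function $\tvp$ and a nonzero $f\in C_c^\infty(X)$ such that
\begin{enumerate}
\item $\tvp$ satisfies the Bolker condition;
\item $\tvp=\vp$ for $x\notin B\setminus K$, and $\|\tvp-\vp\|_{C^r}<\ve$;
\item $f$ is supported in $\overline B$, and $f=f_0$ on $K$;
\item $R_{\tvp}f=0$ on all of $Y$.
\end{enumerate}
\end{theorem}

\begin{remark}
The object $f_0$ is hidden by a coating in a thin layer around $K$, and the surfaces are changed only in that layer. By applying the theorem successively in disjoint balls, we obtain kernels of arbitrarily large dimension.
\end{remark}

The proof occupies the rest of this section. After a translation and a dilation, $B$ is the unit ball. Put $\rho(x)=1-|x|^2$. The construction depends on a large parameter $\Lambda$, which is chosen last. No constant depends on $\Lambda$.

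\subsection{The surfaces near the edge of the ball}
Admissibility gives $\|\nabla\nu\|\leq1/100$ on $\overline B$. So each of the maps $x\mapsto\pm\nu(x,\theta)$ has a unique fixed point $x_\pm(\theta)\in\partial B$, which is smooth in $\theta$. These are the points where $\vp(\cdot,\theta)$ takes its maximum $p_+(\theta)$ and its minimum $p_-(\theta)$ on $\overline B$. Since $-2x_\pm\cdot(x-x_\pm)=\rho(x)+|x-x_\pm|^2$, Taylor's formula and admissibility give
\begin{equation}\label{taylor}
|p_\pm(\theta)-\vp(x,\theta)|\asymp\rho(x)+|x-x_\pm(\theta)|^2,\qquad x\in\overline B.
\end{equation}
Define the \emph{depth} of a surface by $D(y)=c\,(p_+-p)(p-p_-)$, with $c>0$ chosen so that $D\leq1/2$. Then $D$ is smooth, and $\Sigma_y$ meets $B$ exactly when $D(y)>0$. In that case $\Sigma_y$ also meets the connected set $\partial B$. By \eqref{taylor},
\begin{equation}\label{depth}
D(y)\asymp\rho(x)+\min_\pm|x-x_\pm|^2,\qquad x\in\Sigma_y\cap\overline B.
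\end{equation}
In particular, $\nu=\pm x+O(\sqrt{D(y)})$ on $\Sigma_y\cap\overline B$.

\begin{lemma}\label{lem:cross}
There is $c_0>0$ with the following property. If $x_0\in\Sigma_y\cap\partial B$ and $0<s\leq c_0D(y)$, then $\Sigma_y$ contains a point $x$ with $\rho(x)=s$ and $|x-x_0|\leq C\sqrt s$.
\end{lemma}

\begin{proof}
The gradient of $\rho$ along $\Sigma_y$ is $-2x_T$, where $x_T=x-(x\cdot\nu)\nu$. For $x\in\overline B$, take the sign of $x\cdot\nu$. Then
\[
\tfrac{99}{100}|x-x_\pm|\leq|x\mp\nu|\leq|x_T|+1-(x\cdot\nu)^2\leq2|x_T|+\rho .
\]
By \eqref{depth}, $|x_T|\geq c\sqrt{D(y)}$ wherever $0\leq\rho\leq c_0D(y)$, if $c_0$ is small. The gradient line from $x_0$ therefore reaches the level $\rho=s$ after a length at most $Cs/\sqrt{D(y)}\leq C\sqrt s$.
\end{proof}

\subsection{The null function}
We use spherical waves with phases $\psi(x)=|x-z|$, where $|z|=3$. Given $(x_0,\nu_0)\in\partial B\times S^{n-1}$, we can choose $z$ so that $\nabla\psi(x_0)$ is not parallel to $x_0$ and $0<|\nabla\psi(x_0)\cdot\nu_0|<1$.

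By compactness, there are $c_1>0$, such phases $\psi_1,\dots,\psi_N$, and smooth functions $0\leq\eta_1,\dots,\eta_N\leq1$ with the following two properties. First, $x$ and $\nabla\psi_i(x)$ are linearly independent on a compact neighborhood $U_i$ of $\operatorname{supp}\eta_i$. Second, for every $(x_0,\nu_0)$ there is an $i$ such that
\begin{equation}\label{label}
\eta_i(x)=1,\quad c_1\leq|\nabla\psi_i(x)\cdot\nu'|\leq1-c_1\qquad\text{if }|\nu'|=1,\ |x-x_0|+|\nu'-\nu_0|\leq c_1.
\end{equation}
Extend $\psi_i,\eta_i,U_i$ to all integers $i$ with period $N$. These phases have two further properties.
\begin{enumerate}
\item[(P1)] At every critical point in $\overline B$ of $\psi_i|_{\Sigma_y}$, the Hessian is at least $1/5$. Indeed, the level spheres of $\psi_i$ have curvature at least $1/4$ there, while the curvatures of $\Sigma_y$ are at most $1/100$ in absolute value.
\item[(P2)] There is $D_0>0$ such that, for $D(y)\leq2D_0$, the gradient of $\psi_i|_{\Sigma_y}$ is bounded away from zero on $\overline B\cap U_i$. This holds because $\nu=\pm x+O(\sqrt D)$.
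\end{enumerate}
We decrease $D_0$ so that the surfaces with $D\leq2D_0$ miss $K$.

The \emph{$j$th shell} is the set $\{2^{-j}<\rho<2^{1-j}\}$. Fix $\chi\in C_c^\infty((1,2))$ with $0\leq\chi\leq1$ and $\chi=1$ near $3/2$. Fix a large $j_0$, so that in particular the shells with $j\geq j_0$ miss $K$. Put
\[
A_j(x)=\chi(2^j\rho(x))\,\eta_j(x),\qquad a_j=2^{-j^{3/2}},\qquad\lambda_j=2^{(n+1)j}\Lambda,
\]
and
\begin{equation}\label{def:f}
f=\Lambda^{-n}f_0+\sum_{j\geq j_0}a_jA_j\cos(\lambda_j\psi_j).
\end{equation}
The terms have disjoint supports, and $a_j$ decays faster than any power of $2^{-j}$. So $f$ is smooth, nonzero, and supported in $\overline B$. The function in the theorem will be $\Lambda^nf$.

Our estimates are made on the sets $Y_k=\{2^{-k-1}<D<2^{1-k}\}$, $k\geq1$, which cover $\{D>0\}$. Let $g$ be a function on $Y_k$ or $X\times Y_k$ which depends on $k$ and $\Lambda$. We write
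\begin{align*}
g\in\Mc^m&\quad\text{if}\quad|\partial^\alpha g|\leq C_\alpha2^{C_\alpha k}\Lambda^{m+|\alpha|}\quad\text{for all }\alpha,\\
g\in\Nc^m&\quad\text{if}\quad|\partial^\alpha g|\leq C_{\alpha,l}\,2^{-lk}\Lambda^{m+|\alpha|}\quad\text{for all }\alpha,l.
\end{align*}
Thus $\Mc^m\Nc^{m'}\subset\Nc^{m+m'}$, and the two classes agree when $k$ is bounded. We also note that $a_j/a_k=2^{O(\sqrt k)}$ when $j-k$ is bounded.

\begin{lemma}\label{lem:data}
We have $a_k^{-1}R_\vp f\in\Nc^{-(n-1)/2}$. On $\{D\leq2D_0\}$, this function is in $\Nc^m$ for every $m$.
\end{lemma}

\begin{proof}
Let $I_j=R_\vp(A_j\cos\lambda_j\psi_j)$. Parametrize the surfaces by finitely many charts which are smooth in $y$ and independent of $j$. Each derivative of $A_j$ costs a factor $2^j$. By (P1) and stationary phase,
\begin{equation}\label{stat}
|\partial_y^\alpha I_j|\leq C_\alpha2^{C_\alpha j}\Lambda^{|\alpha|-(n-1)/2}.
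\end{equation}
This is summable against $a_j$, which proves the claim on $\{D\geq D_0\}$, where $k$ is bounded.

If $D\leq2D_0$, then (P2) and integration by parts give $|\partial_y^\alpha I_j|\leq C_{\alpha,l}\lambda_j^{|\alpha|}(2^j/\lambda_j)^l$ for every $l$. By \eqref{depth}, $I_j$ vanishes on $Y_k$ unless $j\geq k-C$, and for those $j$ we have $a_j\leq2^{Ck}a_k$. Summing gives the second claim.
\end{proof}

\subsection{Moving the surfaces}
For a function $g(x,y)$ which is small in $C^1$ with respect to $x$, define
\[
F[g](y)=\int_{\{x:\ \vp(x,\theta)+g(x,y)=p\}}f\dd A .
\]
Then $F[0]=R_\vp f$, and the first variation formula gives
\begin{equation}\label{variation}
Lg:=\frac{\mathrm{d}}{\mathrm{d}t}\Big|_{t=0}F[tg]=-\int_{\Sigma_y}(\partial_\nu f+f\operatorname{div}\nu)\frac{g}{|\nabla\vp|}\dd A .
\end{equation}
On the $j$th shell,
\begin{equation}\label{normalder}
-(\partial_\nu f+f\operatorname{div}\nu)=a_j\lambda_jA_j\,\partial_\nu\psi_j\,\sin(\lambda_j\psi_j)+O(2^ja_j).
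\end{equation}

Let $D(y)>0$, and let $j_1$ be the least integer $j\geq j_0$ with $2^{1-j}\leq c_0D(y)$. Then $2^{-j_1}\asymp D(y)$. Take $x_0\in\Sigma_y\cap\partial B$ and $\nu_0=\nu(x_0,\theta)$. One of the indices $j\in[j_1,j_1+N)$ satisfies \eqref{label}. Apply Lemma \ref{lem:cross} with $s=\frac32\,2^{-j}$. Since $j_0$ is large, we find that
\begin{equation}\label{disc}
\text{$\Sigma_y$ contains a disc of radius $c2^{-j}$ on which $A_j=1$ and $c_1\leq|\partial_\nu\psi_j|\leq1-c_1$.}
\end{equation}
The numbers $2^jD(y)$ which arise in this way lie in a compact subset of $(0,\infty)$. Choose $\beta\in C_c^\infty((0,\infty))$, $\beta\geq0$, equal to $1$ on that subset. Put $\beta_j(y)=\beta(2^jD(y))$ and
\begin{equation}\label{def:w}
w(x,y)=\sum_{j\geq j_0}\beta_j(y)\,\lambda_j^{-1}A_j(x)\,(\nabla\vp\cdot\nabla\psi_j)\,\sin(\lambda_j\psi_j(x)).
\end{equation}
On $Y_k$, only terms with $|j-k|\leq C$ occur. The oscillating factors do not depend on $y$. Hence
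\begin{equation}\label{wbounds}
w\in\Mc^{-1},\qquad|w_x|\leq C,\qquad|w_{xy}|\leq C2^k.
\end{equation}

\begin{lemma}\label{lem:positive}
For large $\Lambda$, we have $Lw\geq c\,2^{-nk}a_k$ on $Y_k$.
\end{lemma}

\begin{proof}
By \eqref{variation} and \eqref{normalder},
\[
Lw=\sum_j\beta_ja_j\Big(\int_{\Sigma_y}A_j^2(\partial_\nu\psi_j)^2\sin^2(\lambda_j\psi_j)\dd A+O(2^{-nj}\Lambda^{-1})\Big).
\]
All the integrals are nonnegative. On the disc in \eqref{disc}, the gradient of $\psi_j|_{\Sigma_y}$ is bounded below and the wavelength is much smaller than the radius. So the corresponding integral is at least $c2^{-(n-1)j}$. Therefore
\[
a_k^{-1}Lw\geq c\,2^{-(n-1)k-C\sqrt k}-C\,2^{-nk+C\sqrt k}\Lambda^{-1},
\]
and the lemma follows.
\end{proof}

The next lemma cancels the data exactly. It allows a preliminary displacement $v$, which we need only when $n=3$.

\begin{lemma}\label{lem:solve}
Let $v=0$ or, if $n=3$, let $v\in\Mc^{-2}$ be supported in $\{D\geq2D_0\}$ and in a fixed finite union of the shells $j\geq j_0$. For large $\Lambda$, there is a smooth function $t\in\Nc^{-(n-1)/2}$ on $\{D>0\}$ such that $F[v+tw]=0$. If $n=3$, then also
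\begin{equation}\label{tapprox}
t+\frac{R_\vp f+Lv}{Lw}\in\Nc^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
For real parameters $|t|,|t'|\leq t_0$, put $g=tw+t'\Lambda v$ and
\[
\Fc(y,t,t')=a_k^{-1}F[g](y),\qquad y\in Y_k.
\]
We take $t_0$ so small that $|\nabla g|$ is small. We claim that
\begin{equation}\label{Fbounds}
\partial_t^b\partial_{t'}^{b'}\Fc\in\Mc^0\quad\text{for }b+b'\geq1,\text{ uniformly in }t,t'.
\end{equation}
Let $z\mapsto\Gamma(z,y,s)$ be a local parametrization of $\{\vp=p+s\}$. The displaced surface is the graph $s=s(z,y,t,t')$ determined by $s+g(\Gamma(z,y,s),y)=0$. In the variables $\Lambda z,\Lambda y,\Lambda s,t,t'$, every derivative of $\Lambda g$ is $O(2^{Ck})$. By implicit differentiation, $s$ and its derivatives in $t,t'$ belong to $\Mc^{-1}$, as functions of $(z,y)$. The area element is a smooth function of $z,y,s$ and $\partial_zs$. The surface moves only in shells with $|j-k|\leq C$. There $a_k^{-1}f$, evaluated on the graph, is in $\Mc^0$ together with its derivatives in $t,t'$. This proves \eqref{Fbounds}.

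Now set $t'=\Lambda^{-1}$, suppress it from the notation, and put $m=-(n-1)/2$. Recall that $v=0$ unless $n=3$ and $k$ is bounded. Lemmas \ref{lem:data} and \ref{lem:positive}, with \eqref{Fbounds}, give
\[
\Fc(\cdot,0)\in\Nc^m,\qquad\partial_t\Fc(y,t)\geq c\,2^{-nk}\quad\text{for }|t|\leq t_k:=c'2^{-C'k},
\]
with suitable constants. If $\Lambda$ is large, then $|\Fc(y,0)|<c\,2^{-nk}t_k$ for all $k$ at once. So $\Fc(y,\cdot)$ has exactly one zero $t(y)$ in $[-t_k,t_k]$, and $|t(y)|\leq C_l2^{-lk}\Lambda^m$ for every $l$. By uniqueness, these zeros agree on the overlaps of the $Y_k$. By the implicit function theorem, $t$ is smooth.

Apply $\partial_y^\alpha$ to $\Fc(y,t(y))=0$. This expresses $\partial_t\Fc\cdot\partial^\alpha t$ as a sum of two kinds of terms. One is
\[
-(\partial_y^\alpha\Fc)(y,t)=-\partial_y^\alpha\Fc(y,0)+O(|t|\,2^{Ck}\Lambda^{|\alpha|}).
\]
The others are products of a derivative $\partial_y^\gamma\partial_t^b\Fc$, $b\geq1$, with $b$ derivatives of $t$ of orders less than $|\alpha|$, the total order in $y$ being $|\alpha|$. As $m<0$, induction on $|\alpha|$ gives $t\in\Nc^m$.

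Finally let $n=3$. Expand $0=\Fc(y,t(y),\Lambda^{-1})$ to first order about $t=t'=0$. The result is $a_k^{-1}(R_\vp f+t\,Lw+Lv)\in\Nc^{-2}$. Since $a_k/Lw\in\Mc^0$, this is \eqref{tapprox}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flex}, apart from \textup{(1)} when $n=3$]
Let $\delta=v+tw$, with $v$ and $t$ as in Lemma \ref{lem:solve}. Then $\delta\in\Nc^{-(n+1)/2}$. All its derivatives tend to zero as $D\to0$, so it extends by zero to a smooth function on $X\times Y$. For large $\Lambda$, the equation
\[
\vp(x,\theta)+\delta(x,\theta,p)=p
\]
has a unique solution $p=\tvp(x,\theta)$. Implicit differentiation gives
\begin{equation}\label{size}
|\partial^\alpha(\tvp-\vp)|\leq C_\alpha\Lambda^{|\alpha|-(n+1)/2}.
\end{equation}
By interpolation, $\|\tvp-\vp\|_{C^r}\to0$ as $\Lambda\to\infty$. Also $\tvp=\vp$ outside the shells.

We have $R_{\tvp}f=F[\delta]$. This vanishes where $D>0$ by Lemma \ref{lem:solve}. Where $D\leq0$, the surface has not moved and misses $B$. Thus (2), (3) and (4) hold for $\Lambda^nf$.

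If $n\geq4$, take $v=0$. Then $\tvp\to\vp$ in $C^2$ by \eqref{size}, so the maps $\tilde G_\theta$ are immersions for large $\Lambda$. Lemma \ref{lem:global} gives (1).
\end{proof}

\subsection{The Bolker condition in three dimensions}
Let $n=3$. Now the second derivatives of $\delta$ are only bounded, and we choose $v$ to control the ones which matter. We verify \eqref{rot} for $\Psi=\vp-p+\delta$. Since the first derivatives of $\delta$ are $O(\Lambda^{-1})$, the spaces $\ker\Psi_x$ and $\ker\Psi_y$ tend to those of $\vp-p$. By Lemma \ref{lem:global}, it is therefore enough to arrange that
\begin{equation}\label{goal}
\limsup_{\Lambda\to\infty}\ \sup\ |\delta_{xy}(u,\dot y)|\leq\ve_0 ,
\end{equation}
where $\ve_0>0$ depends only on $\vp$ and $B$. The supremum is over all $(x,y)$ and all unit vectors $u$ and $\dot y=(\dot\theta,\dot p)$ with
\begin{equation}\label{tangent}
\nabla\vp(x,\theta)\cdot u=0,\qquad\dot p=\vp_\theta(x,\theta)\dot\theta .
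\end{equation}

We use two more parameters, a large integer $J$ and a small $\sigma>0$. Since $\int_0^\sigma\mathrm{d}s/s=\infty$, there is $q\in C_c^\infty((0,\sigma))$ with
\begin{equation}\label{log}
q\geq0,\qquad2\pi\int q(s)\,s\dd s=1,\qquad s^2q(s)\leq\sigma .
\end{equation}
This is the logarithmic gain. Below, $O(\Lambda^m)$ denotes an element of $\Mc^m$ on $\{D\geq D_0\}$, with bounds which may depend on $J$ and $\sigma$. Constants written $C$ depend on neither, and $C_J$ depends only on $J$.

\begin{proof}[Proof of \eqref{goal}]
For $j_0\leq j\leq J$, let $\sum_*$ denote the sum over the critical points $x_*$ of $\psi_j|_{\Sigma_y}$ in the $j$th shell. By (P1), these points are locally smooth functions of $y$, and their number is bounded independently of $j$ and $y$. Stationary phase gives
\begin{equation}\label{leading}
I_j=\lambda_j^{-1}\sum_*A_j(x_*)\gamma_*+O(\Lambda^{-2}),\qquad
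\gamma_*=-\frac{2\pi\sin(\lambda_j\psi_j(x_*))}{\sqrt{\det H_*}},
\end{equation}
where $H_*$ is the Hessian of $\psi_j|_{\Sigma_y}$ at $x_*$. Choose smooth functions $0\leq A_j'\leq1$, equal to $1$ on $\operatorname{supp}A_j$ and compactly supported in the intersection of $U_j$ with the $j$th shell. Define
\[
v(x,y)=-2\sum_{j=j_0}^J\sum_*\lambda_j^{-2}\gamma_*\,A_j'(x_*)\,(\nabla\vp\cdot\nabla\psi_j)(x_*,\theta)\;q(|x-x_*|)\,\sin(\lambda_j\psi_j(x)).
\]
This function is smooth and belongs to $\Mc^{-2}$. By (P2), it is supported in $\{D\geq2D_0\}$. If $\sigma$ is small in terms of $J$, its $j$th term is supported in the $j$th shell. So Lemma \ref{lem:solve} applies. We estimate the two parts of $\delta=v+tw$ separately.

\emph{The term $v$.} The only part of $v_{xy}$ which is not $O(\Lambda^{-1})$ arises when the $x$ derivative falls on $\sin(\lambda_j\psi_j(x))$ and the $y$ derivative falls on $\sin(\lambda_j\psi_j(x_*))$. Let $u,\dot y$ satisfy \eqref{tangent}. Since $\nabla\psi_j=\pm\nu$ at $x_*$, we have $|\nabla\psi_j(x)\cdot u|\leq C|x-x_*|$. Differentiating $\vp(x_*,\theta)=p$ in the direction $\dot y$, we also have
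\[
|\partial_{\dot y}\,\psi_j(x_*)|=|\nu\cdot\partial_{\dot y}x_*|
=\frac{|(\vp_\theta(x,\theta)-\vp_\theta(x_*,\theta))\dot\theta|}{|\nabla\vp(x_*,\theta)|}\leq C|x-x_*| .
\]
At most one $j$ contributes at each $x$. Hence, by \eqref{log},
\begin{equation}\label{vpart}
|v_{xy}(u,\dot y)|\leq C\sum_*|x-x_*|^2q(|x-x_*|)+O(\Lambda^{-1})\leq C\sigma+O(\Lambda^{-1}).
\end{equation}

\emph{The term $tw$.} Insert $v$ in \eqref{variation}, use \eqref{normalder}, and write $2\sin^2(\lambda_j\psi_j)=1-\cos(2\lambda_j\psi_j)$. The cosine gains a factor $\Lambda^{-1}$ by stationary phase. We obtain
\[
Lv=-\sum_{j=j_0}^J\sum_*a_j\lambda_j^{-1}\gamma_*A_j'(x_*)\,b_*+O(\Lambda^{-2}),
\]
where
\[
b_*=(\nabla\vp\cdot\nabla\psi_j)(x_*,\theta)\int_{\Sigma_y}A_j\frac{\partial_\nu\psi_j}{|\nabla\vp|}\,q(|x-x_*|)\dd A
\]
is smooth in $y$ and independent of $\Lambda$. The density $q(|x-x_*|)$ has mass $1+O(\sigma)$ on $\Sigma_y$ and is supported within distance $\sigma$ of $x_*$. Also $(\partial_\nu\psi_j)^2=1$ at $x_*$. So $|b_*-A_j(x_*)|\leq C_J\sigma$.

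Put $E=R_\vp f+Lv$. By \eqref{leading},
\[
E=\sum_{j=j_0}^J\sum_*a_j\lambda_j^{-1}\gamma_*A_j'(x_*)\big(A_j(x_*)-b_*\big)+\sum_{j>J}a_jI_j+O(\Lambda^{-2}).
\]
A $y$ derivative of the first sum tends to zero unless it falls on the sine in $\gamma_*$. Using \eqref{stat} for the second sum, we get
\[
\limsup_{\Lambda\to\infty}\ \sup_{D\geq D_0}\big(\Lambda|E|+|E_y|\big)\leq\kappa:=C_J\sigma+C\sum_{j>J}2^{Cj}a_j .
\]
On $\{D\geq D_0\}$ we have $Lw\geq c$ and $|(Lw)_y|\leq C\Lambda$, with constants independent of $J$ and $\sigma$. On $\{D\leq2D_0\}$ we have $a_k^{-1}E\in\Nc^{-2}$, by Lemma \ref{lem:data}. So \eqref{tapprox} gives $\limsup_\Lambda\sup|t_y|\leq C\kappa$. Moreover $2^k|t|\to0$ uniformly. Since $(tw)_{xy}=t_yw_x+t\,w_{xy}$, \eqref{wbounds} yields
\begin{equation}\label{twpart}
\limsup_{\Lambda\to\infty}\ \sup|(tw)_{xy}|\leq C\kappa .
\end{equation}

Choose $J$ large and then $\sigma$ small. Then \eqref{vpart} and \eqref{twpart} give \eqref{goal}. This finishes the proof of Theorem \ref{thm:flex}.
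\end{proof}

\section{Stability of injectivity}\label{sect:rigid}

In this section $\Theta$ has no boundary and carries a smooth positive density $\mathrm{d}\theta$. We allow a real weight $\mu(x,\theta)$, as in \cite{HZ}, and write $R_{\vp,\mu}f=\int_{\Sigma_y}\mu f\dd A$. Data are measured in the norm
\[
\|g\|_*^2=\int_\Theta\int_\rr|\lambda|^{n-1}|\hat g(\theta,\lambda)|^2\dd\lambda\dd\theta ,
\]
where the hat is the Fourier transform in $p$. For hyperplanes, $\|R_\vp f\|_*$ is a constant multiple of $\|f\|_{L^2}$. Our second main theorem says that this quadratic form is continuous in $C^r$.

\begin{theorem}\label{thm:rigid}
Let $n\geq3$ and $r>(n+1)/2$. Let $\vp$ satisfy the Bolker condition, let $\mu$ be smooth, and let $K\subset X$ be compact. There are $\ve_1,C>0$ with the following property. If $\tvp\in C^r$ and $\tilde\mu\in C^{r-1}$ satisfy
\[
\ve:=\|\tvp-\vp\|_{C^r}+\|\tilde\mu-\mu\|_{C^{r-1}}\leq\ve_1
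\]
on a fixed neighborhood of $K\times\Theta$, then
\[
\Big|\,\|R_{\tvp,\tilde\mu}f\|_*^2-\|R_{\vp,\mu}f\|_*^2\,\Big|\leq C\ve\,\|f\|_{L^2}^2\qquad\text{for all }f\in L^2(K).
\]
\end{theorem}

\begin{corollary}\label{cor:critical}
Let $n\geq3$, let $\vp$ satisfy the Bolker condition, and let $K\subset X$ be compact with nonempty interior. Suppose that every covector over $K$ is visible and that $R_\vp$ is injective on $L^2(K)$.
\begin{enumerate}
\item If $r>(n+1)/2$, then $\|f\|_{L^2}\leq C\|R_{\tvp}f\|_*$ on $L^2(K)$, uniformly for $\tvp$ in a $C^r$ neighborhood of $\vp$.
\item If $r<(n+1)/2$, then every $C^r$ neighborhood of $\vp$ contains a smooth $\tvp$ which satisfies the Bolker condition and for which $R_{\tvp}$ is not injective on $L^2(K)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Under the Bolker condition, $\|R_\vp f\|_*^2$ is the quadratic form of a pseudodifferential operator of order zero (see section \ref{sect:main}). By visibility, its principal symbol is positive over $K$. G\aa rding's inequality gives $\|f\|_{L^2}\leq C\|R_\vp f\|_*+C\|f\|_{H^{-1/2}}$. Injectivity and Rellich's lemma remove the last term. Now (1) follows from Theorem \ref{thm:rigid}. Part (2) is Theorem \ref{thm:flex}, applied in a small ball inside $K$.
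\end{proof}

We prove Theorem \ref{thm:rigid} in three steps.

\subsection{Smoothing the phase}
We may lower $r$ so that it is not an integer. Note that $r>2$. By the coarea formula,
\[
\widehat{R_{\vp,\mu}f}(\theta,\lambda)=\int e^{-i\lambda\vp(x,\theta)}a(x,\theta)f(x)\dd x,\qquad a=\mu|\nabla\vp| .
\]
The same holds for $\tvp$ and $\tilde a=\tilde\mu|\nabla\tvp|$, and $\|\tilde a-a\|_{C^{r-1}}\leq C\ve$. Negative $\lambda$ corresponds to replacing $\vp$ by $-\vp$, so we consider $\lambda>0$.

Use a partition of unity $\sum\omega_i^2=1$ on $\Theta$ to reduce to one small convex coordinate patch $V\subset\rr^{n-1}$. Absorb $\omega_i$, the square root of the density, and a cutoff in $x$ into $a$ and $\tilde a$. Cut off $\phi=\tvp-\vp$ outside a neighborhood of their supports, and extend it by zero. In the variable $\xi=\lambda(1,\theta)$ we have $\mathrm{d}\xi=\lambda^{n-1}\dd\lambda\dd\theta$. So we must compare the norms in $L^2(\mathrm{d}\xi)$ of
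\[
Tf(\xi)=\int e^{-i\lambda\vp}af\dd x\qquad\text{and}\qquad\tilde Tf(\xi)=\int e^{-i\lambda\tvp}\tilde af\dd x .
\]
Choose $\chi\in C_c^\infty((1/2,2))$ such that $\sum_\hbar\chi(\hbar\lambda)^2=1$ for large $\lambda$, where $\hbar$ runs over the numbers $2^{-k}$, $k\geq k_0$, and $k_0$ is large. On a bounded range of $\lambda$, the Hilbert--Schmidt norm of $\tilde T-T$ is $O(\ve)$. So it is enough to compare $\sum_\hbar\|\chi(\hbar\lambda)\tilde Tf\|^2$ with $\sum_\hbar\|\chi(\hbar\lambda)Tf\|^2$.

Let $M_\ell$ be convolution in $(x,\theta)$ at scale $\ell$, with a smooth compactly supported kernel of integral one whose moments of orders $1,\dots,\lfloor r\rfloor$ vanish. Put
\[
\vp_\hbar=\vp+M_{\sqrt\hbar}\,\phi,\qquad a_\hbar=a+M_{\sqrt\hbar}(\tilde a-a),\qquad\Phi_\hbar(x,\xi)=\lambda\vp_\hbar(x,\theta),
\]
and
\[
T_\hbar f(\xi)=\chi(\hbar\lambda)\int e^{-i\Phi_\hbar(x,\xi)}a_\hbar f\dd x .
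\]
We use the variable $\zeta=\hbar\xi$, which stays in a compact set. Let $\Sc$ be the class of functions whose derivatives of order $m$ are $O(\hbar^{-m/2})$, for all $m\geq0$. Since $r>2$, the function $\vp_\hbar-\vp$ lies in $\ve\Sc$ together with its first and second derivatives. Also $a_\hbar-a\in\ve\Sc$.

Let $\Phi=\lambda\vp$. The Bolker condition says that $x\mapsto\partial_\zeta\Phi$ is an injective immersion. In particular, $\Phi_{x\zeta}$ is invertible. If $V$ and $\ve$ are small, it follows that on the supports
\begin{equation}\label{lower}
\begin{split}
|\partial_\zeta\Phi_\hbar(x,\zeta)-\partial_\zeta\Phi_\hbar(x',\zeta)|&\geq c|x-x'|,\\
|\nabla\Phi_\hbar(x,\zeta)-\nabla\Phi_\hbar(x,\zeta')|&\geq c|\zeta-\zeta'| .
\end{split}
\end{equation}
The $m$th derivatives in $\zeta$ of the first difference are $O(|x-x'|\hbar^{-m/2})$. The $m$th derivatives in $x$ of the second are $O(|\zeta-\zeta'|\hbar^{-m/2})$.

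\subsection{The smoothed operators}\label{sect:main}
We show that
\begin{equation}\label{mainterm}
\sum_\hbar\|T_\hbar f\|^2=\sum_\hbar\|\chi(\hbar\lambda)Tf\|^2+O(\ve)\|f\|^2,
\end{equation}
and that both sums are $O(\|f\|^2)$. The kernel of $T_\hbar^*T_\hbar$ is
\[
\hbar^{-n}\int e^{i(\Phi_\hbar(x,\zeta)-\Phi_\hbar(x',\zeta))/\hbar}\,\chi^2\,a_\hbar(x,\theta)\,a_\hbar(x',\theta)\dd\zeta .
\]
Split it with a cutoff $\vartheta(x-x')$ which equals $1$ near the diagonal and has small support.

Away from the diagonal, each integration by parts in $\zeta$ gains $\hbar^{1/2}$, by \eqref{lower}. So this part of the kernel is $O(\hbar^\infty)$. Differentiating along the segment from $(\vp,a)$ to $(\vp_\hbar,a_\hbar)$ shows in the same way that it differs from the unperturbed one by $O(\ve\hbar^\infty)$.

Near the diagonal, write $\Phi_\hbar(x,\zeta)-\Phi_\hbar(x',\zeta)=(x-x')\cdot\Omega_\hbar$, where
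\[
\Omega_\hbar(x,x',\zeta)=\int_0^1\nabla\Phi_\hbar(x'+s(x-x'),\zeta)\dd s .
\]
For fixed $x,x'$, the matrix $\partial_\zeta\Omega_\hbar$ is close to a constant invertible matrix on the convex cone over $V$. So $\zeta\mapsto\omega=\Omega_\hbar$ has an inverse $Z_\hbar(x,x',\omega)$. Let $\Omega$ and $Z$ be the unperturbed maps.

The first derivatives of $\Omega_\hbar$ lie in $\Sc$. After all variables are divided by $\sqrt\hbar$, this says that its derivatives of positive order are bounded. Hence the same is true of $Z_\hbar$, and the substitution $\zeta=Z_\hbar$ preserves $\Sc$. The identity
\[
Z_\hbar=Z\big(x,x',\omega-(\Omega_\hbar-\Omega)(x,x',Z_\hbar)\big)
\]
now gives $Z_\hbar-Z\in\ve\Sc$. After the substitution, the kernel is $\int e^{i(x-x')\cdot\eta}b_\hbar(x,x',\hbar\eta)\dd\eta$, with
\[
b_\hbar=\Big[\vartheta\,\chi^2\,a_\hbar(x,\theta)\,a_\hbar(x',\theta)\,|\det\partial_\zeta\Omega_\hbar|^{-1}\Big]_{\zeta=Z_\hbar}.
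\]
The bracket differs by an element of $\ve\Sc$ from the unperturbed bracket, which is a fixed smooth function. So $b_\hbar-b\in\ve\Sc$, where $b$ is the unperturbed amplitude. Both are supported where $|\omega|\asymp1$.

Thus $\sum_\hbar b(x,x',\hbar\eta)$ is an amplitude of order zero, and $\sum_\hbar(b_\hbar-b)(x,x',\hbar\eta)$ satisfies the hypothesis of Theorem \ref{thm:CV} with constants $O(\ve)$. This proves \eqref{mainterm}.

\subsection{The rough remainder}
The exponent $(n+1)/2$ comes from the following estimate.

\begin{lemma}\label{lem:rough}
Let $e(x,\theta,\lambda)$ be supported in a fixed small neighborhood of $\operatorname{supp}a\cup\operatorname{supp}\tilde a$ and in $1/2\leq\hbar\lambda\leq2$. Let $Uf(\xi)=\int e^{-i\Phi_\hbar}ef\dd x$.
\begin{enumerate}
\item If $|(\lambda\partial_\lambda)^me|\leq C$ for $m\leq2$, then $\|U\|\leq C\hbar^{-(n-1)/2}$.
\item If $\hbar\leq\ell\leq\sqrt\hbar$ and $|\partial_{x,\theta}^\alpha(\lambda\partial_\lambda)^me|\leq C_{\alpha m}\ell^{-|\alpha|}$ for all $\alpha,m$, then for every $\sigma>0$,
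\[
\|U\|\leq C_\sigma\hbar^{-\sigma}(\hbar/\ell^2)^{(n-1)/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $e$ is as in (1), and is supported where $x$ and $\theta$ lie in balls of radius $\varrho$. Two integrations by parts in $\lambda$ bound the kernel of $U^*U$ by
\[
C\hbar^{-n}\int\big(1+|\vp_\hbar(x,\theta)-\vp_\hbar(x',\theta)|/\hbar\big)^{-2}\dd\theta ,
\]
the integral being over the ball in $\theta$. As $\nabla\vp_\hbar$ is bounded away from zero, the integral of the integrand over the ball in $x'$ is $O(\hbar\varrho^{n-1})$. Schur's test gives
\begin{equation}\label{schur}
\|U\|\leq C(\varrho^2/\hbar)^{(n-1)/2}.
\end{equation}
With $\varrho\asymp1$, this proves (1).

For (2), take a small $\tau>0$ and put $\varrho=\hbar^{1-\tau}/\ell$, so that $\varrho\geq\ell$. If $\varrho\geq1$, then \eqref{schur} follows from (1). Otherwise write $U=\sum U_{ij}$, using smooth partitions of unity at scale $\varrho$ in $x$ (index $i$) and in $\theta$ (index $j$). Each piece satisfies \eqref{schur} and the derivative bounds in (2).

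The product $U_{ij}^*U_{i'j'}$ vanishes unless the balls $j$ and $j'$ meet. If the balls $i$ and $i'$ are at distance at least $\varrho$, then by \eqref{lower} each integration by parts in $\zeta$ gains $\hbar/(\ell\varrho)=\hbar^\tau$. So the product is $O(\hbar^\infty)$. Likewise $U_{ij}U_{i'j'}^*$ vanishes unless the balls $i$ and $i'$ meet. It is $O(\hbar^\infty)$ if the balls $j$ and $j'$ are at distance at least $\varrho$, by integration by parts in $x$.

The number of pieces is at most a power of $1/\hbar$. By the Cotlar--Stein lemma, \eqref{schur} holds for $U$ itself. This is (2), with $\sigma=(n-1)\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
The operator $\chi(\hbar\lambda)\tilde T-T_\hbar$ has the form in Lemma \ref{lem:rough}, with amplitude
\[
e=\chi(\hbar\lambda)\big[(\tilde a-a_\hbar)e^{-ig}+a_\hbar(e^{-ig}-1)\big],\qquad g=\lambda(\phi-M_{\sqrt\hbar}\,\phi).
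\]
Take H\"older norms in the variables $(x,\theta)/\sqrt\hbar$. Then $g$ is $O(\ve\hbar^{r/2-1})$ in $C^r$, and $\tilde a-a_\hbar$ is $O(\ve\hbar^{(r-1)/2})$ in $C^{r-1}$. These spaces are algebras, and $r>2$. So the first term of $e$ is $O(\ve\hbar^{(r-1)/2})$ in $C^{r-1}$, and the second is $O(\ve\hbar^{r/2-1})$ in $C^r$. The same bounds hold after applying $(\lambda\partial_\lambda)^m$.

Let $\ell$ run over the numbers $2^{-m}\sqrt\hbar\geq\hbar$, $m\geq0$, and let $\ell_0$ be the smallest of them. Write $e=\sum_\ell e_\ell+e'$, where
\[
e_{\sqrt\hbar}=M_{\sqrt\hbar}\,e,\qquad e_\ell=(M_\ell-M_{2\ell})e\quad(\ell<\sqrt\hbar),\qquad e'=e-M_{\ell_0}e .
\]
The H\"older bounds give
\[
|\partial_{x,\theta}^\alpha(\lambda\partial_\lambda)^me_\ell|\leq C\ve(\ell^{r-1}+\ell^r/\hbar)\ell^{-|\alpha|}\leq C\ve\,\ell^r\hbar^{-1}\ell^{-|\alpha|},\qquad
|(\lambda\partial_\lambda)^me'|\leq C\ve\hbar^{r-1}.
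\]
By Lemma \ref{lem:rough}, $e'$ contributes at most $C\ve\hbar^{r-(n+1)/2}$ to the operator norm, and $e_\ell$ contributes at most
\[
C_\sigma\ve\,\hbar^{-\sigma}\ell^{r-n+1}\hbar^{(n-3)/2}\leq C_\sigma\ve\,\hbar^{-\sigma}\max\big(\hbar^{r-(n+1)/2},\hbar^{r/2-1}\big).
\]
The maximum comes from the endpoints $\ell=\hbar$ and $\ell=\sqrt\hbar$, and both its exponents are positive. There are $O(\log(1/\hbar))$ values of $\ell$. For small $\sigma$ we conclude that
\[
\sum_\hbar\|\chi(\hbar\lambda)\tilde T-T_\hbar\|\leq C\ve .
\]
Together with \eqref{mainterm}, this proves the theorem.
\end{proof}

\section{Example applications}\label{sect:examples}

\subsection{Hyperplanes}
Let $\vp=x\cdot\theta$, $\Theta=S^{n-1}$, and let $B$ be the unit ball. The deformed family then has the properties which correspond to those of a regular family of plane curves.

\begin{corollary}\label{cor:planes}
Let $n\geq3$ and $r<(n+1)/2$. There is a smooth family of hypersurfaces $\Sigma_{\theta,p}=\Sigma_{-\theta,-p}$ in $\rr^n$, arbitrarily close to the hyperplanes in $C^r$ and equal to them outside $B$, such that
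\begin{enumerate}
\item the Bolker condition holds;
\item through each point there is exactly one surface with each given tangent hyperplane;
\item some nonzero smooth function supported in $\overline B$ has zero integral over every surface.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:flex}. Under $(\theta,p)\mapsto(-\theta,-p)$, the depth $D$ is even, while $w$ and $v$ are odd. By uniqueness in Lemma \ref{lem:solve}, $t$ is even. So $\tvp$ is odd in $\theta$.

The mixed Hessian of $\lambda\tvp$ is invertible by the Bolker condition. Hence $\theta\mapsto\nabla\tvp/|\nabla\tvp|$ is a local diffeomorphism of $S^{n-1}$ for each $x$. As $n\geq3$, it is a diffeomorphism, which gives (2).
\end{proof}

For $n=3$, the surfaces in $B$ are discs spanned by the round circles of $\partial B$, and their Gauss lifts foliate the unit tangent bundle. These properties and the Bolker condition are the ones established for minimal discs in \cite{ALLS}. Our discs solve no curvature equation, so we do not disprove the conjecture made there. The corollary shows that a proof of it must use more than these properties.

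\subsection{Spheres with centers on a closed surface}
Let $X$ be a bounded convex domain with real-analytic boundary $\Theta$, and let $\vp=|x-\theta|$. This is the model for thermoacoustic tomography, and for ultrasound reflection tomography with coincident source and receiver.

The distance $|x-\theta|$ and the tangential part of $(x-\theta)/|x-\theta|$ determine $x$ smoothly, because $X$ lies on one side of each tangent plane. So the Bolker condition holds. Every covector is visible, and $R_\vp$ is injective by analyticity. Corollary \ref{cor:critical} applies. In $\rr^3$, uniqueness and stability survive all errors in the shape of the wave fronts which are small in $C^r$ for a fixed $r>2$. They do not survive all smooth errors which are small in $C^r$ for $r<2$, even those which preserve the Bolker condition.

\subsection{Surfaces of revolution}
Following \cite{WHQ}, write $x=(x',x_n)$, let $S=Q\times\rr$ with $Q$ a smooth hypersurface in $\rr^{n-1}$, and consider the surfaces
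\[
\Psi_0(x;s,\vy):=|x'-\vy'|^2-h(s,x_n-y_n)=0,\qquad\vy\in S .
\]
Here $h(s,u)$ is a smooth profile. As in \cite[Theorem 3.2]{WHQ}, we assume that $h_s\neq0$ and $\partial_u(h_u/h_s)\neq0$.

Let $\Theta$ be a compact piece of $S$, and let $X$ be an open set disjoint from $S$. Suppose that for $x\in X$ and $\vy\in\Theta$ the equation $\Psi_0=0$ has exactly one solution $s=\vp(x,\vy)$, and that $\vp$ satisfies the Bolker condition. By \cite[Theorem 3.2 and section 5.1]{WHQ}, this is the case for spheres and spheroids when $X$ is the interior of a convex cylinder $S$. If $Q$ is real-analytic, their transforms are injective.

Theorem \ref{thm:flex} applies to these families. Since the vertical direction is invisible, we can do better, and keep the rotational symmetry of each surface.

\begin{theorem}\label{thm:rev}
Let $n\geq3$, let $X'$ be a nonempty open set with compact closure in $X$, and let $m\in\mathbb N$ and $\ve>0$. There is a smooth compactly supported function $g(x_n,s,\vy)$, with $\|g\|_{C^m}<\ve$, such that the surfaces of revolution
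\[
|x'-\vy'|^2=h(s,x_n-y_n)-g(x_n,s,\vy),\qquad\vy\in\Theta,
\]
satisfy the Bolker condition on $X'$, and some nonzero $f\in C_c^\infty(X')$ has zero integral over all of them.
\end{theorem}

\begin{proof}
We follow section \ref{sect:flex}, with $y=(\vy,s)$ and with $\Psi_0$ in place of $\vp-p$. Take a small admissible ball $B$ with $\overline B\subset X'$, and normalize it as before. Since $x'\neq\vy'$, the normal $\nu$ stays away from the vertical on a neighborhood of $\overline B$. Define $f$ by \eqref{def:f}, with $f_0=0$, $\eta_j=1$ and $\psi_j=x_n$. Now (P2) holds for all $y$. The proof of Lemma \ref{lem:data} gives $a_k^{-1}R_\vp f\in\Nc^{-l}$ for every $l$.

By Lemma \ref{lem:cross}, a surface with $D>0$ contains a disc of radius $c2^{-j}$ on which $A_j=1$, for some $j$ with $2^{-j}\asymp D$. Choose the $\beta_j$ accordingly. Let $\vartheta(x_n)$ be a cutoff which equals $1$ on the range of $x_n$ in $\overline B$ and has slightly larger support. If $B$ is small, every surface which meets $\overline B$ passes through all heights in $\operatorname{supp}\vartheta$ while staying in $X$. So $h$ is defined and positive there. Replace \eqref{def:w} by
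\[
w=\vartheta(x_n)\,\partial_{x_n}\Psi_0\sum_{j\geq j_0}\beta_j(y)\lambda_j^{-1}\sin(\lambda_jx_n).
\]
This function does not depend on $x'$, and $w\in\Mc^{-1}$.

Expand the products of sines and cosines in $Lw$. Apart from the constant terms of $\sin^2(\lambda_jx_n)$, each term oscillates in $x_n$ at a frequency $\lambda_i\pm\lambda_j\neq0$, comparable to $\max(\lambda_i,\lambda_j)$. Here $i\geq k-C$ labels a shell, and $|j-k|\leq C$. Integration by parts gives
\[
a_k^{-1}\Big(Lw-\frac12\sum_j\beta_ja_j\int_{\Sigma_y}A_j\,\nu_n^2\dd A\Big)\in\Nc^{-l}\quad\text{for every }l .
\]
On $\Sigma_y$, the function $x_n$ is a coordinate, and $\nu_n$ is a nonvanishing multiple of $h_u/h_s$, whose derivative in $x_n$ is nonzero. So the integral of $\nu_n^2$ over the disc above is at least $c2^{-(n+1)j}$. Hence $Lw\geq c\,2^{-(n+2)k}a_k$ for large $\Lambda$.

The bound \eqref{Fbounds} also holds. Indeed, $|w|\leq C2^{-k}$, so by \eqref{taylor} the displaced surface meets only shells with $i\geq k-C$. Each derivative of the $i$th term of $f$ costs at most an additional factor $2^{Ci}$, and $\sum_{i\geq k-C}2^{Ci}a_i\leq2^{C'k}a_k$.

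The proof of Lemma \ref{lem:solve}, with $v=0$ and $2^{-(n+2)k}$ in place of $2^{-nk}$, now gives a function $t$ in every $\Nc^{-l}$ with $F[tw]=0$. Then $g=tw$, extended by zero to $\{D\leq0\}$, is smooth and tends to zero in $C^\infty$ as $\Lambda\to\infty$. On the compact set $\overline{X'}$, the Bolker condition persists under $C^2$-small perturbations. This proves the theorem.
\end{proof}

\section{Conclusion}
For unweighted Radon transforms over hypersurfaces in dimension $n\geq3$, the Bolker condition and the visibility of all singularities do not give uniqueness. Some further structure, such as the symmetry and analyticity used in \cite{WHQ}, is needed. Stable injectivity is an open condition on the surfaces in $C^r$ for $r>(n+1)/2$, and it is not open for $r<(n+1)/2$.

We have not decided the endpoint $r=(n+1)/2$, which is $C^2$ in three dimensions. Our construction also moves each surface independently of the others. It therefore leaves open the injectivity problem for families generated by a Riemannian metric, such as geodesic spheres and the minimal discs of \cite{ALLS}.

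\end{document}
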